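\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools,mathrsfs}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\PP}{\mathbf P}
\newcommand{\OO}{\mathscr O}
\newcommand{\JJ}{\mathscr J}
\newcommand{\LL}{\mathscr L}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\title[Mahler and Koksma classes of points]
{On the Mahler and Koksma classifications in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

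\begin{document}

\begin{abstract}
In 1939, Koksma classified transcendental numbers by their approximation
by algebraic numbers, and his classes are known to be those of Mahler.
For a point $\xi$ of $\R^n$ or $\CC^n$, let $\omega_d(\xi)$ measure the
small values at $\xi$ of integer polynomials of degree at most $d$, and let
$\omega_d^*(\xi)$ measure the distance from $\xi$ to their zero sets. We
prove that every nonalgebraic point satisfies
$\omega_d^*\leq\omega_d\leq C(\omega_d^*+1)$ with $C$ independent of $d$.
Consequently, the two classifications agree in every dimension, contrary
to a conjecture of Schmidt. For algebraically independent coordinates one
may take $C=2n(3n+1)$, which extends Wirsing's approximation theorem to
hypersurfaces with the optimal order $d^n$. We also show that $C$ must grow
at least like $\sqrt n$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\KK$ be $\R$ or $\CC$, and let $\Lambda_d$ be the group of polynomials
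in $\Z[X_1,\ldots,X_n]$ of total degree at most $d$. The \emph{height}
$H(P)$ of a polynomial is the largest absolute value of its coefficients,
and $Z_\KK(P)$ is its zero set in $\KK^n$. For $\xi\in\KK^n$, let
$\omega_d(\xi)$ and $\omega_d^*(\xi)$ be the suprema of the real numbers
$w$ for which
\[
  0<|P(\xi)|\leq H(P)^{-w},
  \qquad\text{respectively}\qquad
  0<\dist\bigl(\xi,Z_\KK(P)\bigr)\leq H(P)^{-w-1},
\]
has infinitely many solutions $P\in\Lambda_d$.

For $n=1$, these are the exponents of Mahler~\cite{Mahler} and
Koksma~\cite{Koksma}. In 1961, Wirsing~\cite{Wirsing} proved that every
transcendental real number satisfies
\begin{equation}\label{eq:wirsing}
  \omega_d\leq\omega_d^*+d-1
  \qquad\text{and}\qquad
  \omega_d\leq2\omega_d^*-1.
\end{equation}
Since $\omega_d^*\leq\omega_d$, either inequality shows that the two
exponents lead to the same classes of numbers; see
\cite[Chap.~3]{Bugeaud}.

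Yu~\cite{Yu} extended Mahler's classification to points. Suppose that
$\Q(\xi)$ has transcendence degree $t\geq1$. Then $\xi$ is a
\emph{$U$-point} if $\omega_d(\xi)=\infty$ for some $d$, an
\emph{$S$-point} if $\omega_d(\xi)=O(d^t)$, and a \emph{$T$-point}
otherwise. Replacing $\omega_d$ by $\omega_d^*$ defines the $U^*$-, $S^*$-
and $T^*$-points. Koksma's classification in several variables and
approximation by hypersurfaces were investigated by
Schmidt~\cite{Schmidt06,Schmidt07}; see the survey
\cite[\S3.5]{Waldschmidt}. As recorded by Kristensen, Pedersen and
Weiss~\cite[\S1]{KPW}, the relation between the two classifications was
left open in~\cite{Schmidt06}, with the conjecture that they do not agree.

The difficulty comes from singularities. Near a point of multiplicity $m$
on its zero set, a polynomial is as small as the $m$-th power of the
distance to that point. Accordingly, the elementary comparison is
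\begin{equation}\label{eq:elementary}
  \omega_d^*+1\leq\omega_d+1\leq d\,(\omega_d^*+1);
\end{equation}
we include a proof in Lemma~\ref{lem:zero-free}, without any claim of
novelty. This identifies the classes $U$ and $U^*$, but leaves room for a
$T$-point to be an $S^*$-point. Our main theorem replaces the factor $d$ by
a constant.

\begin{theorem}\label{thm:main}
Let $\xi\in\KK^n$ have at least one transcendental coordinate. There is a
constant $C$ such that
\begin{equation}\label{eq:main}
  \omega_d^*(\xi)\leq\omega_d(\xi)\leq C\bigl(\omega_d^*(\xi)+1\bigr)
  \qquad\text{for every }d\geq1.
\end{equation}
If the coordinates of $\xi$ are algebraically independent, one may take
$C=2n(3n+1)$.
\end{theorem}

This settles the comparison of the two classifications.

\begin{corollary}\label{cor:classes}
In $\R^n$ and in $\CC^n$, for every $n\geq1$, we have $S=S^*$, $T=T^*$ and
$U=U^*$. The same holds if $d^t$ is replaced, in the definition of the
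classes, by any other function of $d$ that is at least $1$.
\end{corollary}

It also extends Wirsing's theorem on approximation by algebraic numbers.
Inequality~\eqref{eq:elementary} gives only the order $d^{n-1}$ in the next
statement.

\begin{corollary}\label{cor:wirsing}
If $\xi\in\R^n$ has algebraically independent coordinates, then
\[
  \omega_d^*(\xi)+1\geq\frac1{2n(3n+1)}\left(\binom{n+d}{n}-1\right)
  \qquad(d\geq1).
\]
\end{corollary}

The order $d^n$ is best possible, since
$\omega_d(\xi)=\binom{n+d}{n}-1$ for almost all $\xi\in\R^n$; see
\cite[\S2.1]{KPW}. Our second theorem shows that the constant in
\eqref{eq:main} has to depend on the dimension, and that the first
inequality in~\eqref{eq:wirsing} has no analogue in many variables.

\begin{theorem}\label{thm:example}
Let $d\geq2$ and $n\geq d(d+1)$. There are points $\xi\in\R^n$ with
algebraically independent coordinates for which $\omega_d^*(\xi)$ is finite
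and arbitrarily large, and
\[
  \omega_d(\xi)>\frac d2\bigl(\omega_d^*(\xi)+1\bigr).
\]
This holds whether real or complex zeros are used to define $\omega_d^*$.
\end{theorem}

\begin{remark}
For algebraically independent coordinates, the best constant $C_n$ in
\eqref{eq:main} thus satisfies $\sqrt n\ll C_n\ll n^2$. We do not determine
its exact order. Note also that hypersurfaces cannot be replaced by
algebraic points in Corollary~\ref{cor:classes}. A pair formed by a
Liouville number and an $S$-number is a $U$-point, but algebraic points of
bounded degree approximate it only to a finite order.
\end{remark}

Earlier, Amoroso~\cite{Amoroso} related small values of integer polynomials
in several variables to the distance to their zeros, with polynomials
ordered by the size $\deg P+\log H(P)$. Here the degree is fixed while the
height tends to infinity, and the issue is the dependence of the resulting
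exponent on the degree. To our knowledge, no comparison with a factor
independent of $d$ was known for $n\geq2$.

For the proof of Theorem~\ref{thm:main}, suppose that $\omega_d$ is much
larger than $\omega_d^*$. A polynomial $P$ that is very small at $\xi$ is
then equally small on a comparatively large polydisc. We use multiplier
ideals to find integer polynomials whose degree, height and value at $\xi$
are close to those of a fractional power $P^c$. Passing from a very
singular hypersurface to one of lower degree in this way goes back to
Bombieri~\cite{Bombieri}, Skoda~\cite{Skoda} and
Esnault--Viehweg~\cite{EV}. To control the height as well, we treat the
coefficients of $P$ as variables and use Viehweg's fibre product
trick~\cite{Viehweg}. If $P$ is irreducible, two of the new polynomials are
coprime. A combination of them, of degree at most $d$, then contradicts the
definition of $\omega_d$. The points of Theorem~\ref{thm:example} are limits
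of rapidly convergent sequences, in the tradition of the constructions of
$U_m$- and $T$-numbers by LeVeque and Schmidt; see
\cite[Chap.~7]{Bugeaud}.

\section{Preliminaries}

\emph{Notation.} Distances in $\CC^n$ are taken in the maximum norm. We put
$N_d=\binom{n+d}{n}$, the rank of $\Lambda_d$, and
$\Gamma_d=\{0,1,\ldots,d\}^n$. A polynomial of degree at most $d$ is
determined by its values on $\Gamma_d$. The constants implied by $\ll$,
$\gg$ and $\asymp$ may depend on $n$, $d$ and the other fixed data, but not
on the varying polynomials. Such constants do not affect the exponents.

\subsection{Heights and zero-free polydiscs}

We use Gelfond's inequality: for nonzero polynomials of bounded degree,
\begin{equation}\label{eq:gelfond}
  H(PQ)\asymp H(P)H(Q);
\end{equation}
see~\cite[\S1.6]{BG}.

Let $\xi\in\KK^n$ have a transcendental coordinate $\xi_i$. The multiples
of $X_i$ show that $\omega_d(\xi)$ and $\omega_d^*(\xi)$ are at least $-1$.
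If $P$ has a zero at distance $r\leq1$ from $\xi$, then
$|P(\xi)|\ll rH(P)$. Hence $\omega_d^*(\xi)\leq\omega_d(\xi)$. The next
lemma is the only way in which an upper bound for $\omega_d^*$ enters the
proof of Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:zero-free}
Let $\xi$ be as above and let $A>\omega_d^*(\xi)+1$. For every
$P\in\Lambda_d$ with $P(\xi)\ne0$, we have
\begin{equation}\label{eq:zero-free}
  |P(z)|\ll|P(\xi)|
  \qquad\bigl(z\in\CC^n,\ |z-\xi|\leq H(P)^{-A}\bigr).
\end{equation}
Moreover, \eqref{eq:elementary} holds.
\end{lemma}

\begin{proof}
There is $c_0>0$ such that no $Q\in\Lambda_d$ with $Q(\xi)\ne0$ has a zero
in $\KK^n$ within $c_0H(Q)^{-A}$ of $\xi$. Put $H=H(P)$, fix
$v\in\Gamma_d$, and let $D\in\Lambda_d$ be the derivative of $P$ along $v$.
The polynomials $P$, $D$ and $P\pm D$ have height $\ll H$. Hence there is
$\rho\leq1$, with $\rho\asymp H^{-A}$, such that those among them that are
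nonzero at $\xi$ are nonzero at $\xi+sv$ for all $s\in\KK$ with
$|s|\leq\rho$.

Put $f(s)=P(\xi+sv)$. We claim that $|f|\ll|f(0)|$ on $[0,\rho]$ or on
$[-\rho,0]$. If $\KK=\CC$, this follows by factoring $f$. If $\KK=\R$ and
$D(\xi)\ne0$, then $f$ and $f'$ have constant signs on $[-\rho,\rho]$, so
$|f|$ is monotone there. If $\KK=\R$ and $D(\xi)=0$, then $f+f'$ and $f-f'$
both have the sign of $f(0)$ on $[-\rho,\rho]$. Thus $|f'|\leq|f|$, and
$|f|\leq3|f(0)|$ on this interval. This proves the claim.

By equivalence of norms on polynomials of degree at most $d$, we get
$|f(H^{-A})|\ll|f(0)|$. The polynomial $P(\xi+H^{-A}X)$ is therefore
$\ll|P(\xi)|$ on $\Gamma_d$, and so are its coefficients. This gives
\eqref{eq:zero-free}. It also gives $H\ll H^{Ad}|P(\xi)|$, whence
$\omega_d(\xi)+1\leq dA$.
\end{proof}

\subsection{Two lemmas on lattices}

The first lemma recovers a short vector from a short tensor. Tensor powers
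of a Euclidean space carry the induced Euclidean norm.

\begin{lemma}\label{lem:tensor}
Let $\Lambda$ be a Euclidean lattice of rank $N$, let $U$ be a subgroup,
and let $G\in\Lambda^{\otimes s}$. Suppose that $G$ is not a sum of tensors
$v_1\otimes\cdots\otimes v_s$ each having a factor in $U$. Then there is
$v\in\Lambda\setminus U$ with $\|v\|\leq\gamma_N\|G\|^{1/s}$, where
$\gamma_N$ depends only on $N$.
\end{lemma}

\begin{proof}
By Hermite's theorem, $\Lambda$ has a basis $b_1,\ldots,b_N$ for which
$\prod\|b_i\|$ is at most a constant, depending only on $N$, times the
covolume. The Gram matrix of the vectors $b_i/\|b_i\|$ has trace $N$ and
determinant bounded below. Hence its eigenvalues are at least
$\gamma_N^{-2}$ for a suitable $\gamma_N$, and those of its $s$-th tensor
power are at least $\gamma_N^{-2s}$. Writing
$G=\sum_Ia_I\,b_{i_1}\otimes\cdots\otimes b_{i_s}$ with $a_I\in\Z$, we
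obtain
\[
  |a_I|\,\|b_{i_1}\|\cdots\|b_{i_s}\|\leq\gamma_N^s\|G\|
  \qquad\text{for every }I.
\]
By hypothesis, there is $I$ with $a_I\ne0$ such that no $b_{i_j}$ lies in
$U$. Take for $v$ the shortest of these $s$ vectors.
\end{proof}

The second lemma plays the part of the resultant. It lowers the height of
two coprime polynomials at the expense of the degree.

\begin{lemma}\label{lem:coprime}
Let $\xi\in\CC^n$ and $1\leq e\leq d/(3n+1)$. Let $Q_1,Q_2\in\Lambda_e$ be
nonzero and have no nonconstant common factor. Then there is a nonzero
$F\in\Lambda_d$ such that
\[
  H(F)\ll\max_iH(Q_i)^{1/2},
  \qquad |F(\xi)|\ll\max_i|Q_i(\xi)|.
\]
\end{lemma}

\begin{proof}
We may assume that the coefficients of $Q_1$ and $Q_2$, taken together, are
coprime. Put $Y=\max_iH(Q_i)$, give $\Lambda_{d-e}^2$ its standard
Euclidean structure, and let $W$ be the kernel of
\[
  \Phi:\Lambda_{d-e}^2\longrightarrow\Lambda_d,
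  \qquad\Phi(B_1,B_2)=B_1Q_1+B_2Q_2.
\]
By coprimality and Gauss's lemma, every element of $W$ has the form
$(BQ_2,-BQ_1)$ with $B$ an integer polynomial, and all
$B\in\Lambda_{d-2e}$ occur. Thus $W$ has rank $b\geq N_{d-2e}$. Its nonzero
vectors have length $\gg Y$ by~\eqref{eq:gelfond}, so its covolume is
$\gg Y^b$ by Minkowski's theorem.

Since $W$ is primitive, the orthogonal projection of $\Lambda_{d-e}^2$ to
$W^\perp$ is a lattice of covolume $\ll Y^{-b}$ and of rank
$a=2N_{d-e}-b>0$. It contains a nonzero vector of length $\ll Y^{-b/a}$.
The real extension of $\Phi$ maps this vector to a nonzero element $F$ of
$\Lambda_d$, with
\[
  H(F)\ll Y^{1-b/a},\qquad |F(\xi)|\ll\max_i|Q_i(\xi)|.
\]
Finally, $d-e\geq3ne$ gives
\[
  \frac{N_{d-2e}}{N_{d-e}}
  =\prod_{i=1}^n\left(1-\frac e{d-e+i}\right)
  \geq1-\frac{ne}{d-e}\geq\frac23,
\]
and therefore $b/a\geq1/2$.
\end{proof}

\subsection{Multiplier ideals}

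Let $\mathcal X$ be a smooth complex projective variety, $D$ an effective
divisor on $\mathcal X$, and $c>0$ a rational number. The \emph{multiplier
ideal} $\JJ(cD)$ is the coherent ideal sheaf of functions $g$ such that
$|g|^2|f|^{-2c}$ is locally integrable, where $f$ is a local equation of
$D$. It is trivial outside $D$. It can also be computed on a log
resolution; see~\cite[\S\S9.2.A, 9.3.D]{Lazarsfeld}. In particular, it is
defined over $\Q$ when $\mathcal X$ and $D$ are. We use the following case
of Nadel's vanishing theorem~\cite[Theorem~9.4.8]{Lazarsfeld}, in additive
notation.

\begin{theorem}[Nadel]\label{thm:nadel}
If $\LL$ is a line bundle on $\mathcal X$ such that
$\LL-K_{\mathcal X}-cD$ is ample, then
$H^j(\mathcal X,\LL\otimes\JJ(cD))=0$ for every $j>0$.
\end{theorem}

\section{Fractional powers of small polynomials}

This section is devoted to the following statement. The polynomials $R_k$
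will serve later to rule out common factors.

\begin{proposition}\label{prop:root}
Let $\xi\in\CC^n$, let $A,w,\varepsilon>0$, let $0<c<1$ be rational, and
put $e=\lfloor cd\rfloor$. Let $H_k\to\infty$, and let $P_k,R_k\in\Lambda_d$
have height at most $H_k$. Suppose that $R_k$ is nonconstant, irreducible
over $\Q$ and not a divisor of $P_k$ in $\Q[X_1,\ldots,X_n]$, and that
\begin{equation}\label{eq:small}
  |P_k(z)|\leq H_k^{-w}\qquad(z\in\CC^n,\ |z-\xi|\leq H_k^{-A}).
\end{equation}
Then, for infinitely many $k$, there is $Q_k\in\Lambda_e$, not divisible by
$R_k$, such that
\begin{equation}\label{eq:root}
  H(Q_k)\leq H_k^{c+\varepsilon},
  \qquad |Q_k(\xi)|\leq H_k^{-cw+nA+\varepsilon}.
\end{equation}
\end{proposition}

\subsection{The parameter variety}

Consider the rational points
\[
  u_k=([P_k],[R_k])\in\PP^{N_d-1}\times\PP^{N_d-1}.
\]
Choose a minimal Zariski closed set $V_0$, over $\CC$, that contains $u_k$
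for infinitely many $k$, and discard the other indices. By minimality,
$V_0$ is irreducible, and each proper closed subset contains $u_k$ for only
finitely many $k$. Being the closure of a set of rational points, $V_0$ is
defined over $\Q$.

Let $V\to V_0$ be a projective resolution of singularities over $\Q$, and
put $\sigma=\dim V\geq0$. After discarding finitely many indices, we may
regard the $u_k$ as points of $V(\Q)$. Passing to a subsequence, we may also
assume that they converge to a point $u_\infty\in V(\CC)$. Every
$u\in V(\CC)$ determines two nonzero polynomials $P_u,R_u$ up to scalars.
Let $M$ be the pullback to $V$ of $\OO(1)$ from the first factor.

Fix a very ample line bundle $B$ on $V$, defined over $\Q$, and a positive
multiple $E$ of $B$ such that $E-\sigma B-K_V$ is ample. On a dense open
set, the embedding defined by $E$ is given by polynomials in the
coordinates of $V_0$. Hence there is $\kappa>0$ such that the corresponding
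multiplicative height satisfies
\begin{equation}\label{eq:E-height}
  H_E(u_k)\leq H_k^\kappa
\end{equation}
for all large $k$. With these data fixed, choose a positive integer $s$
such that
\begin{equation}\label{eq:s}
  cs\in\Z,\qquad\tau:=\kappa+\sigma(w+1)<\varepsilon s.
\end{equation}

\subsection{An auxiliary section}

Put $\mathcal X=V\times(\PP^n)^s$. After homogenization, the product
$P_u(x_1)\cdots P_u(x_s)$ is a nonzero section of
$sM\boxtimes\OO(d,\ldots,d)$. Let $D$ be its divisor, and put
\[
  \JJ=\JJ(cD),\qquad\LL=(E+csM)\boxtimes\OO(e,\ldots,e).
\]

\begin{lemma}\label{lem:section}
There is a section $G\in H^0(\mathcal X,\LL\otimes\JJ)$, defined over $\Q$,
such that, for all large $k$, the polynomial $G(u_k,\cdot)$ does not vanish
identically on $Z_\CC(R_k)^s$.
\end{lemma}

\begin{proof}
Let $u_0$ be any one of the points $u_k$. By the Nullstellensatz, there is
$y\in\CC^n$ with $R_{u_0}(y)=0$ and $P_{u_0}(y)\ne0$. We first find a
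section that is nonzero at $p=(u_0,y,\ldots,y)$.

In each factor $\PP^n$, choose $n$ hyperplanes meeting only at $y$. On $V$,
choose $\sigma$ general members of $|B|$ through $u_0$. Since $B$ is very
ample, their intersection is finite and avoids the closed set
$\{u:P_u(y)=0\}$, which does not contain $u_0$. These $\sigma+ns$ divisors
cut out a finite subscheme $Z\subset\mathcal X$ that contains $p$ and is
disjoint from $D$.

Their Koszul complex resolves $\OO_Z$. It remains exact after tensoring
with $\LL\otimes\JJ$, because $\JJ$ is trivial near $Z$, while away from $Z$
the complex is locally split. We obtain a resolution of $\LL|_Z$ by direct
sums of the sheaves $\LL_a\otimes\JJ$, where
\[
  \LL_a=(E+csM-a_0B)\boxtimes\OO(e-a_1,\ldots,e-a_s),
\]
with $0\leq a_0\leq\sigma$ and $0\leq a_i\leq n$ for $i\geq1$. The class
$\LL_a-K_{\mathcal X}-cD$ is the exterior product of the ample class
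$E-a_0B-K_V$ and of classes of degree
\[
  e-a_i+n+1-cd\geq e+1-cd>0
\]
on the factors $\PP^n$. It is therefore ample. By Theorem~\ref{thm:nadel},
no term of the resolution has higher cohomology, so
$H^0(\mathcal X,\LL\otimes\JJ)\to H^0(Z,\LL|_Z)$ is onto. Thus some section
is nonzero at $p$. The space $H^0(\mathcal X,\LL\otimes\JJ)$ has a basis
defined over $\Q$, and we take for $G$ a basis element with $G(p)\ne0$.

The set of $u\in V(\CC)$ for which $G(u,\cdot)$ is nonzero somewhere on
$Z_\CC(R_u)^s$ is constructible. It contains a Euclidean neighborhood of
$u_0$, since $R_u$ has zeros close to $y$ when $u$ is close to $u_0$. Hence
it contains a dense Zariski open set, and so it contains $u_k$ for all
large $k$.
\end{proof}

\subsection{Specialization}

We now evaluate $G$ at the points $u_k$. Implied constants may depend on
$s$ and $G$, but not on $k$.

\begin{proof}[Proof of Proposition~\ref{prop:root}]
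The bundle $E+csM$ is very ample. Let $t=(t_0,\ldots,t_m)$ be a basis of its
sections over $\Q$, with $t_0(u_\infty)\ne0$. After multiplying $G$ by an
integer, we may write $G=\sum_\mu g_\mu(t)x^\mu$. Here the $g_\mu$ are
linear forms with integer coefficients, and the monomials $x^\mu$ have
degree at most $e$ in each of $x_1,\ldots,x_s\in\CC^n$. Represent the image
of $u_k$ in $\PP^m$ by a primitive integer vector $t(u_k)$, and put
\[
  G_k=\sum_\mu g_\mu\bigl(t(u_k)\bigr)x^\mu\in\Lambda_e^{\otimes s}.
\]
Write $Y_k=H(P_k)\leq H_k$. Logarithmic Weil heights are additive in the
line bundle up to bounded functions~\cite[\S2.3]{BG}. Thus
\eqref{eq:E-height} gives
\begin{equation}\label{eq:t-height}
  |t(u_k)|\ll H_k^\kappa Y_k^{cs}.
\end{equation}

Take a small coordinate ball about $u_\infty$ on which $t_0$ and one fixed
coefficient of $P_u$ do not vanish. Let $p(u,\cdot)$ be $P_u$ divided by
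this coefficient, and put $g=G/t_0$. Both are holomorphic, and
$|p(u_k,\cdot)|\asymp|P_k|/Y_k$ for large $k$. By the definition of $\JJ$,
the function
\[
  |g(u,x)|^2\prod_{i=1}^s|p(u,x_i)|^{-2c}
\]
is integrable on compact sets. Let $x$ range over a fixed bounded set. Let
$\Delta$ be the polydisc about $(u_k,x)$ of radius $r_0=H_k^{-w-1}$ in $u$
and of radius $r_i\leq1$ in $x_i$. The mean value inequality for $|g|^2$ on
$\Delta$ gives
\begin{equation}\label{eq:mean}
  |g(u_k,x)|\ll r_0^{-\sigma}
  \prod_{i=1}^s\Bigl(r_i^{-n}\sup_{(u,z)\in\Delta}|p(u,z_i)|^c\Bigr).
\end{equation}

Let $J\subseteq\{1,\ldots,s\}$, and suppose that $x_i\in\{\xi,\bar\xi\}$ for
$i\in J$ and $x_i\in\Gamma_e$ for $i\notin J$. For $i\in J$, take
$r_i=H_k^{-A}$. Since $P_k$ has real coefficients, \eqref{eq:small} also
holds about $\bar\xi$. Hence, on $\Delta$,
\[
  |p(u,z_i)|\ll H_k^{-w}/Y_k+r_0\ll H_k^{-w}/Y_k.
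\]
For $i\notin J$, take $r_i=1$ and use $|p(u,z_i)|\ll1\leq H_k/Y_k$. Now
$|G_k(x)|\leq|t(u_k)|\,|g(u_k,x)|$, and the powers of $Y_k$ coming from
\eqref{eq:t-height} and~\eqref{eq:mean} cancel. We obtain
\begin{equation}\label{eq:Gk}
  |G_k(x)|\ll H_k^\tau\,
  \bigl(H_k^{nA-cw}\bigr)^{|J|}\bigl(H_k^{c}\bigr)^{s-|J|}.
\end{equation}

Give $\Lambda_e$ the Euclidean norm defined by
\[
  \|Q\|_k^2=H_k^{-2c}\sum_{v\in\Gamma_e}|Q(v)|^2
  +H_k^{2(cw-nA)}\bigl(|Q(\xi)|^2+|Q(\bar\xi)|^2\bigr).
\]
As both $\xi$ and $\bar\xi$ occur, the same formula gives the Hermitian
extension of this norm to complex polynomials. Therefore $\|G_k\|_k^2$ is
the sum of the $|G_k(x)|^2$ over the tuples $x$ considered above, each
multiplied by the product of the corresponding weights. By~\eqref{eq:Gk},
$\|G_k\|_k\ll H_k^\tau$.

Let $U$ be the group of multiples of $R_k$ in $\Lambda_e$. A tensor having a
factor in $U$ vanishes on $Z_\CC(R_k)^s$. By Lemma~\ref{lem:section}, we may
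thus apply Lemma~\ref{lem:tensor} to $G_k$. It provides
$Q_k\in\Lambda_e\setminus U$ with $\|Q_k\|_k\ll H_k^{\tau/s}$. Since
$\tau/s<\varepsilon$ by~\eqref{eq:s}, this gives~\eqref{eq:root} for all
large $k$ in our subsequence.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

The first inequality in~\eqref{eq:main} was proved in Section~2. For the
second, fix $d$. We may assume that $\omega_d^*(\xi)$ is finite. Then
$\omega:=\omega_d(\xi)$ is finite by~\eqref{eq:elementary}. Fix
$A>\omega_d^*(\xi)+1$.

\subsection{Algebraically independent coordinates}

Put $c=1/(3n+1)$ and $e=\lfloor cd\rfloor$. It suffices to show that
$\omega\leq2nA/c$. Suppose the contrary. Then $2\omega-2nA/c>\omega$, so we
may choose $0<w<\omega$ and $0<\varepsilon<1-c$ such that
\begin{equation}\label{eq:choice}
  \frac{2(cw-nA-\varepsilon)}{c+\varepsilon}>\omega.
\end{equation}

Let $w<w'<\omega$. There are infinitely many primitive irreducible
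$P_k\in\Lambda_d$ with $|P_k(\xi)|\leq H(P_k)^{-w'}$. Indeed, otherwise
$|P(\xi)|\gg H(P)^{-w'}$ would hold for all irreducible $P\in\Lambda_d$,
and then for all nonzero $P\in\Lambda_d$ by~\eqref{eq:gelfond}. Put
$H_k=H(P_k)$. By Lemma~\ref{lem:zero-free}, \eqref{eq:small} holds for all
large $k$. Let $\mathcal Q_k$ be the set of nonzero polynomials in
$\Lambda_e$ that satisfy the two bounds~\eqref{eq:root}.

We claim that, for all large $k$, the set $\mathcal Q_k$ is nonempty and
its elements have no nonconstant common factor. Suppose that this fails for
infinitely many $k$. If $\mathcal Q_k$ is empty, let $R_k$ be one of $X_1$
and $X_1+1$ that does not divide $P_k$. Otherwise, let $R_k$ be a primitive
irreducible common factor. In this case~\eqref{eq:gelfond} gives
$H(R_k)\ll H_k^{c+\varepsilon}$, so $H(R_k)<H_k$ for large $k$. As $P_k$ is
primitive and irreducible, $R_k$ does not divide it. Proposition~\ref{prop:root},
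applied along these indices, gives an element of some $\mathcal Q_k$ that is
not divisible by $R_k$. This contradiction proves the claim.

Take $k$ large and $Q_1\in\mathcal Q_k$. By~\eqref{eq:choice},
$|Q_1(\xi)|<1$, so $Q_1$ is nonconstant. It has $r\leq e$ distinct
irreducible factors over $\Q$. For $1\leq i\leq r$, choose
$Q^{(i)}\in\mathcal Q_k$ not divisible by the $i$-th factor. Each factor
divides $\sum_ia^iQ^{(i)}$ for at most $r$ integers $a$. Hence, for some
$1\leq a\leq r^2+1$, this sum is a polynomial $Q_2$ coprime to $Q_1$.
Lemma~\ref{lem:coprime} now gives a nonzero $F_k\in\Lambda_d$ with
\[
  H(F_k)\ll H_k^{(c+\varepsilon)/2},
  \qquad0<|F_k(\xi)|\ll H_k^{-(cw-nA-\varepsilon)}.
\]
These values tend to zero, so infinitely many $F_k$ are distinct. By
\eqref{eq:choice}, we get $\omega_d(\xi)>\omega$, which is absurd. This
proves~\eqref{eq:main} with $C=2n(3n+1)$.

\subsection{The general case}

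We may assume that $\xi'=(\xi_1,\ldots,\xi_t)$ is a transcendence basis of
$\Q(\xi)$. Identify $\Q(\xi')$ with $\Q(Y)$, where $Y=(Y_1,\ldots,Y_t)$, and
put $g=[\Q(\xi):\Q(\xi')]$. In a fixed basis of this extension,
multiplication by $\xi_i$ has a matrix $M_i/q$, where $q\ne0$ and the
entries of the $M_i$ belong to $\Z[Y]$. Let $\delta\geq2$ be an integer
bounding their degrees. Neither $g$ nor $\delta$ depends on $d$.

For $P\in\Lambda_d$ with $P(\xi)\ne0$, put
\[
  \widetilde P=\det\bigl(q^dP(M_1/q,\ldots,M_n/q)\bigr)
  =q^{dg}\operatorname{N}_{\Q(\xi)/\Q(\xi')}\bigl(P(\xi)\bigr).
\]
This is a nonzero element of $\Z[Y]$ of degree at most $g\delta d$ and of
height $\ll H(P)^g$. The minimal polynomial of a primitive element of the
extension has simple roots at $Y=\xi'$, and these extend to holomorphic
functions of $Y$. Hence there are holomorphic maps
$\varphi_1,\ldots,\varphi_g$ from a neighborhood of $\xi'$ to $\CC^n$,
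independent of $P$, such that $\varphi_1(\xi')=\xi$ and
$\widetilde P=q^{dg}\prod_jP\circ\varphi_j$. By Lemma~\ref{lem:zero-free},
there is $c_1>0$ such that
\begin{equation}\label{eq:norm}
  |\widetilde P(y)|\ll H(P)^{g-1}|P(\xi)|
  \qquad\bigl(|y-\xi'|\leq c_1H(P)^{-A}\bigr).
\end{equation}

Suppose that $g<w<\omega$, and choose distinct $P_k\in\Lambda_d$ with
$0<|P_k(\xi)|\leq H(P_k)^{-w}$. Put $H_k=H(P_k)^{2g}$ and
$\widetilde w=(w-g)/(2g)$. For large $k$, we have
$H(\widetilde P_k)\leq H_k$, and~\eqref{eq:norm} gives
$|\widetilde P_k|\leq H_k^{-\widetilde w}$ on the polydisc of radius
$H_k^{-A}$ about $\xi'$. Apply Proposition~\ref{prop:root} in $t$ variables
and in degree $g\delta d$, with $c=1/(g\delta)$. For $R_k$ take one of the
polynomials $Y_1+j$, $0\leq j\leq g\delta d$, that does not divide
$\widetilde P_k$. The resulting polynomials are nonzero and have degree at
most $d$. Letting $\varepsilon\to0$, we find that
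\[
  \widetilde w-g\delta tA\leq\max\{\omega_d(\xi'),0\}\leq2t(3t+1)A.
\]
The last inequality follows from the case already treated, since
$\omega_d^*(\xi')\leq\omega_d^*(\xi)$. Consequently,
\[
  \omega_d(\xi)\leq g+2gt(g\delta+6t+2)\bigl(\omega_d^*(\xi)+1\bigr),
\]
and this is also true if $\omega\leq g$.

It remains to absorb the term $g$. The box principle gives
$\omega_2(\xi)\geq0$. Hence, by~\eqref{eq:elementary},
$\omega_d^*(\xi)+1\geq\omega_2^*(\xi)+1\geq1/2$ for $d\geq2$. For $d=1$,
\eqref{eq:main} follows directly from~\eqref{eq:elementary}. The theorem is
proved.\qed

\begin{proof}[Proof of Corollaries~\ref{cor:classes} and~\ref{cor:wirsing}]
By~\eqref{eq:main}, the exponents $\omega_d(\xi)$ and $\omega_d^*(\xi)$ are
infinite for the same values of $d$. Moreover, for any function
$\psi\geq1$, one of them is $O(\psi(d))$ if and only if the other is. This
proves the first corollary. For the second, combine Theorem~\ref{thm:main}
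with the bound $\omega_d(\xi)\geq N_d-1$ given by the box principle.
\end{proof}

\section{Proof of Theorem~\ref{thm:example}}

We construct a random point that is infinitely often close to $d$ conjugate
hyperplanes, at $d$ different distances. Their product is then very small
at this point. The distances are chosen so that no hypersurface comes too
close.

\subsection{A family of affine subspaces}

Since $n\geq d(d+1)$, we may name $d(d+1)$ of the coordinates $y_{i,l}$,
with $1\leq i\leq d$ and $0\leq l\leq d$. Put $x_i=y_{i,d}$, and write $y$
for the $n-d$ coordinates other than $x_1,\ldots,x_d$. For an integer
$T\geq2$ and $b\in\Z^d$ with $|b|\ll T^d$, put
\[
  \ell_i=\sum_{l=0}^dT^ly_{i,l}-b_i,
  \qquad Z=\{\ell_1=\cdots=\ell_d=0\}.
\]
Implied constants below are independent of $T$ and $b$. Define $a_0=0$ and
$a_j=(d+1)j-d$ for $1\leq j\leq d$. Thus
\begin{equation}\label{eq:weights}
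  1=a_1<\cdots<a_d=d^2,
  \qquad a_1+\cdots+a_d=\frac{d(d^2+1)}2.
\end{equation}

\begin{lemma}\label{lem:order}
If a nonzero $Q\in\Lambda_d$ vanishes to order exactly $j$ along $Z$, then
$H(Q)\gg T^{a_j}$.
\end{lemma}

\begin{proof}
We may assume that $j\geq1$. Write
$\partial_{i,l}=\partial/\partial y_{i,l}$. The directions of $Z$ are
spanned by the derivations $T\partial_{i,l}-\partial_{i,l+1}$, with
$0\leq l<d$, and by the partial derivatives in the unnamed coordinates. The
$\partial_{i,0}$ span a complement. Hence there are $\nu\in\Z_{\geq0}^d$,
with $|\nu|=j$, and a product $D$ of at most $d-j$ of the listed tangent
derivations, such that $D\prod_i\partial_{i,0}^{\nu_i}Q$ is a nonzero
constant on $Z$. This constant is an integer, because $Z$ contains an
integer point.

Each $\partial_{i,d}-T^d\partial_{i,0}$ is tangent to $Z$, and the
derivatives of $Q$ of order less than $j$ vanish on $Z$. Therefore
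\[
  \Bigl|D\prod_i\partial_{i,d}^{\nu_i}Q\Bigr|
  =T^{dj}\Bigl|D\prod_i\partial_{i,0}^{\nu_i}Q\Bigr|\geq T^{dj}
  \qquad\text{on }Z.
\]
At the point $x=b/T^d$, $y=0$ of $Z$, the left-hand side is
$\ll T^{d-j}H(Q)$.
\end{proof}

\subsection{Zeros near a random point}

Fix a totally real algebraic integer of degree $d$ whose conjugates
$\theta_1,\ldots,\theta_d$ are permuted by the full symmetric group. Such
numbers exist by Hilbert's irreducibility theorem. Put
\[
  L_j=T^{-d}\sum_{i=1}^d\theta_j^{i-1}\ell_i\qquad(1\leq j\leq d).
\]
The real affine change of coordinates $(x,y)\mapsto(L,y)$ and its inverse
have bounded coefficients. Fix an integer $A\geq2$ and put
$\delta_j=T^{-Aa_j}$. For $y^0$ in a bounded set, consider the box
\[
  \mathcal B(T,b,y^0)=\bigl\{0\leq L_j\leq\delta_j\ (1\leq j\leq d),\quad
  y\in y^0+[0,T^{-1}]^{n-d}\bigr\}.
\]
Let $\pi(Q,r)$ be the probability that a uniformly distributed point of this
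box lies within $r$ of $Z_\CC(Q)$.

We use the following consequence of the Brudnyi--Ganzburg
inequality~\cite{BrGa}. If $f\ne0$ is a real polynomial in $n$ variables of
degree at most $m$, where $m\geq1$, then
\begin{equation}\label{eq:remez}
  \operatorname{vol}\{z\in[0,1]^n:|f(z)|\leq\eta H(f)\}\ll_{n,m}\eta^{1/m}.
\end{equation}

\begin{lemma}\label{lem:box}
For every nonzero real polynomial $Q$ of degree at most $m$, where
$m\geq1$, and every $r>0$, we have
\begin{equation}\label{eq:box-crude}
  \pi(Q,r)\ll_m\bigl(rT^{Ad^2}\bigr)^{1/m}.
\end{equation}
There is also a constant $C_1$, depending only on $d$, such that every
nonzero $Q\in\Lambda_d$ of height $Y$ satisfies
\begin{equation}\label{eq:box-fine}
  \pi(Q,r)\ll\bigl(r\,Y^A(TY)^{C_1}\bigr)^{1/d}.
\end{equation}
\end{lemma}

\begin{proof}
Let $M$ be the height of $Q$ as a polynomial in the variables
$L_i/\delta_i$ and $T(y-y^0)$, in which the box is the unit cube. If
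$r\leq\delta_d$ and a point $\zeta$ of the box is within $r$ of a zero of
$Q$, then $|Q(\zeta)|\ll Mr/\delta_d$. Thus~\eqref{eq:box-crude} follows
from~\eqref{eq:remez}. It is trivial if $r>\delta_d$.

Now let $Q\in\Lambda_d$. Write $Q=\sum_\nu q_\nu(y)L^\nu$, and let $\Sigma$
be the set of $\nu$ with $q_\nu\ne0$. The Galois group permutes the $L_i$,
and permutes the $q_\nu$ accordingly. Hence $\Sigma$ is invariant under all
permutations of the coordinates. Put
\[
  j=\min_{\nu\in\Sigma}|\nu|,
  \qquad\mu=\min_{\nu\in\Sigma}\sum_i\nu_ia_i.
\]
Then $j$ is the order of $Q$ along $Z$, and Lemma~\ref{lem:order} gives
$\delta_j\gg Y^{-A}$. After multiplication by $T^{d^2}$ and by a fixed
integer, the coefficients of the $q_\nu$ become algebraic integers of degree
at most $d!$ with conjugates $\ll T^{d^2}Y$. Taking norms, we get
$H(q_\nu)\gg(T^{d^2}Y)^{-d!}$ for $\nu\in\Sigma$. Therefore
\begin{equation}\label{eq:M}
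  M\gg T^{-A\mu-d}\,(T^{d^2}Y)^{-d!}.
\end{equation}

We claim that
\begin{equation}\label{eq:truncated}
  \sum_i\nu_i\,a_{\min\{i,j\}}\geq\mu\qquad(\nu\in\Sigma).
\end{equation}
If $j=0$, then $\mu=0$ and there is nothing to prove. Let $j\geq1$.
Rearranging $\nu$ in nonincreasing order keeps it in $\Sigma$ and does not
increase the sum, so we may assume that $\nu_1\geq\cdots\geq\nu_d$. If
$\nu_i=0$ for all $i>j$, the claim follows from the definition of $\mu$.
Otherwise $\nu_1,\ldots,\nu_j\geq1$, and the sum is at least
$a_1+\cdots+a_j$. On the other hand, $\Sigma$ contains a nonincreasing
$\nu'$ with $|\nu'|=j$, and
\[
  \mu\leq\sum_i\nu_i'a_i\leq a_1+\cdots+a_j.
\]
This proves~\eqref{eq:truncated}.

By~\eqref{eq:truncated}, the height of $Q$ in the variables
$L_i/\max\{\delta_i,\delta_j\}$ and $y-y^0$ is $\ll YT^{-A\mu}$. Suppose that
$r\leq\delta_j$ and that a point $\zeta$ of the box is within $r$ of a zero
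of $Q$. Using~\eqref{eq:M}, we obtain
\[
  |Q(\zeta)|\ll YT^{-A\mu}\,r/\delta_j\ll M\,r\,Y^A(TY)^{C_1}
\]
for a suitable $C_1$. Thus~\eqref{eq:box-fine} follows
from~\eqref{eq:remez}. It is trivial if $r>\delta_j$, since then
$rY^A\gg1$.
\end{proof}

\subsection{The limit point}

Put $T_1=2$, $T_{k+1}=T_k^{2Ad^2}$, and $\xi^{(0)}=0$. Given
$\xi^{(k-1)}$, let $y^0$ be its $y$-component, and choose $b\in\Z^d$ so that
the forms $\ell_i$ attached to $T_k$ and $b$ satisfy
$0\leq\ell_i(\xi^{(k-1)})<1$. Let $\xi^{(k)}$ be uniformly distributed in
$\mathcal B(T_k,b,y^0)$. In the coordinates $(L,y)$, we see that
$|\xi^{(k)}-\xi^{(k-1)}|\ll T_k^{-1}$. Hence the sequence is uniformly
bounded, so $|b|\ll T_k^d$ and $y^0$ is bounded, as required above. It
converges to a random point $\xi\in\R^n$ with
\begin{equation}\label{eq:tail}
  |\xi-\xi^{(k)}|\ll T_{k+1}^{-1}.
\end{equation}
We apply Lemma~\ref{lem:box} to $\xi^{(k)}$ conditionally on $\xi^{(k-1)}$.

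If an integer polynomial of degree $m\geq1$ vanishes at $\xi$, it has a zero
within $O(T_{k+1}^{-1})$ of $\xi^{(k)}$. By~\eqref{eq:box-crude}, this has
probability $\ll_mT_{k+1}^{-1/(2m)}$ for every $k$. Thus the coordinates of
$\xi$ are almost surely algebraically independent.

Put $\lambda=2d(N_d+1)$ and $C_2=C_1(\lambda+1)+\lambda$. These numbers do
not depend on $A$. Let $Q\in\Lambda_d$ have height $Y\geq2$, and choose $k$
with $T_k\leq Y^\lambda<T_{k+1}$. Suppose that $Q$ has a complex zero within
$Y^{-A-C_2}$ of $\xi$. By~\eqref{eq:tail}, this zero lies within
$2Y^{-A-C_2}$ or within $O(T_{k+1}^{-1})$ of $\xi^{(k)}$. By
\eqref{eq:box-fine} and~\eqref{eq:box-crude}, the probability of this is
\[
  \ll\bigl(Y^{-C_2}(T_kY)^{C_1}\bigr)^{1/d}+T_{k+1}^{-1/(2d)}
  \ll Y^{-N_d-1}.
\]
There are $O(Y^{N_d-1})$ polynomials of height $Y$ in $\Lambda_d$. By the
Borel--Cantelli lemma, almost surely
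\begin{equation}\label{eq:upper}
  \omega_d^*(\xi)+1\leq A+C_2,
\end{equation}
with complex zeros and hence also with real zeros.

Finally, let $P_k=T_k^{d^2}L_1\cdots L_d$, formed at the $k$-th step. This
is a norm form in $\ell_1,\ldots,\ell_d$, so $P_k\in\Lambda_d$ and
$H(P_k)\ll T_k^{d^2}$. By~\eqref{eq:tail}, we have
$|L_j(\xi)|\ll T_k^{-Aa_j}$. Using~\eqref{eq:weights}, we obtain almost
surely
\[
  0<|P_k(\xi)|\ll T_k^{d^2-Ad(d^2+1)/2},
  \qquad\text{whence}\qquad
  \omega_d(\xi)\geq\Bigl(\frac d2+\frac1{2d}\Bigr)A-1.
\]
For large $A$, this and~\eqref{eq:upper} give
$\omega_d(\xi)>\frac d2(\omega_d^*(\xi)+1)$. Moreover,
$\omega_d^*(\xi)+1\geq A/2$ by~\eqref{eq:elementary}, so $\omega_d^*(\xi)$
can be made arbitrarily large.\qed

\begin{thebibliography}{99}

\bibitem{Amoroso}
F.~Amoroso, \emph{Values of polynomials with integer coefficients and
distance to their common zeros}, Acta Arith. \textbf{68} (1994), 101--112.

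\bibitem{Bombieri}
E.~Bombieri, \emph{Algebraic values of meromorphic maps}, Invent. Math.
\textbf{10} (1970), 267--287.

\bibitem{BG}
E.~Bombieri and W.~Gubler, \emph{Heights in Diophantine Geometry},
Cambridge University Press, 2006.

\bibitem{BrGa}
Yu.~A. Brudnyi and M.~I. Ganzburg, \emph{On an extremal problem for
polynomials in $n$ variables}, Math. USSR-Izv. \textbf{7} (1973), 345--356.

\bibitem{Bugeaud}
Y.~Bugeaud, \emph{Approximation by Algebraic Numbers}, Cambridge University
Press, 2004.

\bibitem{EV}
H.~Esnault and E.~Viehweg, \emph{Sur une minoration du degr\'e
d'hypersurfaces s'annulant en certains points}, Math. Ann. \textbf{263}
(1983), 75--86.

\bibitem{Koksma}
J.~F. Koksma, \emph{\"Uber die Mahlersche Klasseneinteilung der
transzendenten Zahlen und die Approximation komplexer Zahlen durch
algebraische Zahlen}, Monatsh. Math. Phys. \textbf{48} (1939), 176--189.

\bibitem{KPW}
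S.~Kristensen, S.~H. Pedersen and B.~Weiss, \emph{Some remarks on Mahler's
classification in higher dimension}, arXiv:1606.06064 (2016).

\bibitem{Lazarsfeld}
R.~Lazarsfeld, \emph{Positivity in Algebraic Geometry II}, Springer, 2004.

\bibitem{Mahler}
K.~Mahler, \emph{Zur Approximation der Exponentialfunktion und des
Logarithmus I, II}, J. Reine Angew. Math. \textbf{166} (1932), 118--150.

\bibitem{Schmidt06}
W.~M. Schmidt, \emph{Mahler and Koksma classification of points in $\R^n$
and $\CC^n$}, Funct. Approx. Comment. Math. \textbf{35} (2006), 307--319.

\bibitem{Schmidt07}
W.~M. Schmidt, \emph{Diophantine approximation by algebraic hypersurfaces
and varieties}, Trans. Amer. Math. Soc. \textbf{359} (2007), 2221--2241.

\bibitem{Skoda}
H.~Skoda, \emph{Estimations $L^2$ pour l'op\'erateur $\bar\partial$ et
applications arithm\'etiques}, S\'eminaire P.~Lelong 1975/76, Lecture Notes
in Math. 578, Springer, 1977, 314--323.

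\bibitem{Viehweg}
E.~Viehweg, \emph{Weak positivity and the additivity of the Kodaira
dimension for certain fibre spaces}, Adv. Stud. Pure Math. \textbf{1}
(1983), 329--353.

\bibitem{Waldschmidt}
M.~Waldschmidt, \emph{Report on some recent advances in Diophantine
approximation}, arXiv:0908.3973 (2009).

\bibitem{Wirsing}
E.~Wirsing, \emph{Approximation mit algebraischen Zahlen beschr\"ankten
Grades}, J. Reine Angew. Math. \textbf{206} (1961), 67--77.

\bibitem{Yu}
K.~Yu, \emph{A generalization of Mahler's classification to several
variables}, J. Reine Angew. Math. \textbf{377} (1987), 113--126.

\end{thebibliography}

\end{document}
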